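\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{secnumber}[theorem]{}
\numberwithin{equation}{theorem}

\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ee}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\title{Frobenius structures on arbitrary rigid irregular connections}
\author{Claude}
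\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every rigid flat $G$-connection with rational exponents becomes an overconvergent $F$-isocrystal at almost all primes, once its exponential factors are multiplied by Dwork's $\pi$. The group $G$ is any reductive group, the base is a smooth variety of any dimension, the singularities are arbitrary, and cohomological rigidity is not assumed. This extends the theorem of Esnault--Groechenig to irregular connections and confirms, for almost all primes, an expectation of Xu--Yi. The main tool is a Frobenius pullback functor on algebraic irregular connections that preserves their exponential factors. We also compute the wild local monodromy of the resulting $F$-isocrystals, show that irreducibility and full semisimple monodromy are inherited from characteristic zero, and obtain $\ell$-adic companions.
\end{abstract}

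\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rigid connections and their rescalings}

\begin{secnumber}\label{n:rigid}
Let $U$ be a smooth connected complex variety and $G$ a reductive group, possibly disconnected, with Lie algebra $\mathfrak g$. A \emph{$G$-connection} $E$ on $U$ is an algebraic $G$-bundle with a flat connection. No regularity is imposed at infinity. We write $E(V)$ for the connection attached to a representation $V$. We say that $E$ has \emph{rational exponents} if its pullback to every curve has quasi-unipotent formal monodromy.

A \emph{formal deformation} of $E$ is a compatible system of deformations over the rings $\C[\eps]/\eps^j$. Given a smooth compactification $\jmath:U\to\overline U$, a formal deformation \emph{preserves the formal types} if it is constant on the formal punctured discs transverse to the boundary divisors at general points. We call $E$ \emph{rigid} if, for some $\overline U$, every formal deformation preserving the formal types is constant.

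Thus $E$ is isolated among connections with its formal types, but it may be a non-reduced point. Cohomological rigidity, that is $H^1(\overline U,\jmath_{!*}E(\mathfrak g))=0$, implies rigidity. Rigidity with a fixed determinant of finite order is covered by the groups $\{g\in\GL_r:\det(g)^l=1\}$.
\end{secnumber}

\begin{secnumber}\textbf{Rescaling.}
Let $\pi^{p-1}=-p$. The connection $d+dx$ on $\mathbb A^1$ has no Frobenius structure, whereas $d+\pi\,dx$ is Dwork's $F$-isocrystal. So an irregular connection must be rescaled before one looks for a Frobenius structure.

There is an intrinsic way to do so. Multiplying all exponential factors by a real number $\lambda>0$ does not change their order of growth on sectors. The Stokes data of $E$ therefore define a $G$-connection $E_\lambda$ whose exponential factors are $\lambda$ times those of $E$ \cite[\S4.5]{Moc11}. If $E$ is regular, then $E_\lambda=E$. For the $\theta$-connections and Airy connections, $\lambda$ is the parameter appearing in \cite[\S1.1]{XY26}. If $E$ is rigid, then $E_\lambda$ is algebraic in a transcendental $\lambda$, and we can substitute $\pi$ for $\lambda$.
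\end{secnumber}

\subsection{Frobenius structures}

\begin{secnumber}\textbf{Earlier results.}
Esnault and Groechenig showed that rigid connections on projective varieties are $F$-isocrystals at almost all primes \cite{EG20}. They later treated regular singularities \cite{EG25}. In the irregular case, Frobenius structures were found for Bessel equations by Dwork and Sperber \cite{Dw74,Sp77} and for Bessel $G$-connections by Xu--Zhu \cite{XZ22}. Xu--Yi \cite{XY26} constructed them for $\theta$-connections and Airy connections. The last two works use an explicit geometric Langlands correspondence for each family. For $\GL_r$ on $\mathbb P^1$ one also has Arinkin's algorithm \cite{Ari10}, from which Sabbah deduced that these rigid connections are of exponential-geometric origin \cite{Sab22}.

Xu and Yi expect a Frobenius structure on any rigid irregular connection with suitable coefficients, and they note that the method of Esnault--Groechenig does not apply \cite[Remark 1.2.5]{XY26}. Our main result gives this structure at almost all primes, in every dimension.
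\end{secnumber}

\begin{theorem}[\S\ref{ss:proof}]\label{t:main}
Let $E$ be a rigid $G$-connection on $U$ with rational exponents. After shrinking $U$, there exist a finitely generated ring $A\subset\C$ smooth over $\mathbb Z$, a model of $U$ over $A$, and integers $n,f\ge1$ with the following properties.

\textup{(i)} For a real $\lambda>0$ transcendental over $A$, the connection $E_\lambda$ has a model over a finitely generated $A[\lambda]$-algebra that embeds in $A(\!(\lambda^{1/n})\!)$.

\textup{(ii)} Let $k=\mathbb F_q$, let $A\to W(k)$ be any homomorphism, and let $E_\pi$ be obtained by substituting $\pi^{1/n}$ for $\lambda^{1/n}$. Then $E_\pi$ defines an overconvergent $G$-isocrystal $E_\pi^\dagger$ on $U_k$. Over a finite extension of the coefficient field, $E^\dagger_\pi$ has a $G$-valued Frobenius structure for the $q^f$-th power Frobenius.
\end{theorem}

The $F$-isocrystal extends over the part of $U$ that was removed (Remark \ref{r:extend}). The theorem applies, for instance, to all the cohomologically rigid isoclinic connections of Jakob--Yun \cite{JY23} that have rational exponents.

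\begin{secnumber}\textbf{Method.}
A local lift $F$ of Frobenius multiplies pole orders by $p$, so it does not act on any moduli space of irregular connections. We correct it as follows. Put $\ee^Q=(\cO,d+dQ)$. For $R>1$ we consider the category $\cC_R$ of algebraic connections that are, locally in the $p$-adic analytic topology, of the form $\bigoplus_a L_a\otimes\ee^{\pi Q_a}$. Here the $Q_a$ are prescribed and $L_a$ is logarithmic, with Taylor series of radius $>1/R$. We set
\[
\Phi\Bigl(\bigoplus_a L_a\otimes \ee^{\pi Q_a^\sigma}\Bigr)=\bigoplus_a F^*L_a\otimes \ee^{\pi Q_a},
\]
where $\sigma$ is the Frobenius of $W(k)$. The proof then has three steps.

(i) For $R\le\sqrt p$, Dwork's exponential glues these local formulas to an equivalence $\Phi:\cC_R^\sigma\to\cC_{R^{1/p}}$ (Theorem \ref{t:Phi}). This step does not use rigidity.

(ii) The categories $\cC_R$ are stable under extensions (Proposition \ref{p:ext}). Hence $\Phi$ identifies formal deformations, and it permutes the finitely many rigid objects of $\cC_R$.

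(iii) The connection $E_\pi$ lies in $\cC_R$ for $R=p^{C/(p-1)}$, with $C$ independent of $p$ (Proposition \ref{p:uniform}). For large $p$ this is within the range allowed in (i).
\end{secnumber}

\begin{rem}
(i) The idea of letting Frobenius permute a finite set of rigid objects is due to Esnault--Groechenig and de Jong; see the introduction of \cite{EG25}. Frobenius descent goes back to Christol--Dwork \cite{CD94} and Berthelot \cite{Ber00}. For logarithmic connections, Abe--Yu \cite{AY26} realise Frobenius pullback as an \'etale self-map of an analytic open subset of the moduli space. Gluing a formal type back into an isocrystal on a curve and applying GAGA appears in \cite[Theorem 6.1.2]{XY26}. We also rely on the good formal structures of Kedlaya and Mochizuki, and on Mochizuki's boundedness theorem \cite{Moc26}.

(ii) For their two families, Xu--Yi obtain an explicit range of primes and $f=1$, and they identify the Frobenius traces. Theorem \ref{t:main} does not give this finer information.
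\end{rem}

\subsection{Application to monodromy and companions}

\begin{theorem}[\S\ref{s:mono}]\label{t:mono}
Fix finitely many representations $V'$ of $G$. In Theorem \ref{t:main}, one can choose $A$ so that the following also hold for each of them.

\textup{(i)} On a good model (\ref{n:model}), the Levelt--Turrittin decomposition of $E_\pi(V')$ on a disc transverse to the boundary converges on the whole open unit disc. The $p$-adic slopes of $E_\pi^\dagger(V')$ there are the formal slopes of $E(V')$.

\textup{(ii)} If $E(V')$ is irreducible, then $E_\pi^\dagger(V')$ is geometrically irreducible. If $G$ is connected semisimple and is the differential Galois group of $E$, then $G$ is the geometric monodromy group of $E_\pi^\dagger$.

\textup{(iii)} If $G$ is connected semisimple and $E(V')$ is irreducible, then the $F$-isocrystal $E_\pi^\dagger(V')$ is pure of weight zero and has an $\ell$-adic companion for every $\ell\ne p$. When $U$ is a curve, the Swan conductors of the companions are the irregularities of $E(V')$.
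\end{theorem}

For $\theta$-connections and special Airy connections, results of this kind are \cite[Theorems 1.3.2, 1.3.6, 5.2.2]{XY26}.

\subsection{Organisation of the paper}
Section \ref{s:formal} contains the preparations in characteristic zero. The functor $\Phi$ is built in Section \ref{s:Phi}. Theorem \ref{t:main} is proved in Section \ref{s:main}, and Theorem \ref{t:mono} in Section \ref{s:mono}.

\section{Good formal structures and rigidity}\label{s:formal}

\subsection{Irregular types}

\begin{secnumber}
Let $X$ be smooth and projective over a base, with geometrically connected fibres of dimension $d$. Let $D=\bigcup D_i$ be a relative strict normal crossings divisor. Put $X^\circ=X-D$, and let $D_i^\circ$ be the complement in $D_i$ of the other components.

A \emph{chart} is an affine open $Y\subset X$ with \'etale coordinates $x_1,\dots,x_d$ such that $D\cap Y=\{x_1\cdots x_d=0\}$. Each $x_i$ is either a unit or an equation of a component of $D$. We put $\theta_i=x_i\partial/\partial x_i$ and use the same symbol for its action through a connection.

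A function $Q\in\cO(Y-D)$ has \emph{order} $m\in\mathbb N^d$ if $x^mQ$ is regular on $Y$ and invertible along $\{x^m=0\}$. We take $m_i=0$ when $x_i$ is a unit. Regular functions have order $0$, and adding a regular function does not change the order.

An \emph{irregular type} is a subsheaf of sets $\Sigma\subset\cO(*D)/\cO$ which, on the charts of some covering, is generated by finitely many functions $Q_a$ with the following property. All $Q_a$ and all $Q_a-Q_b$ have an order, and each of these two sets of orders is totally ordered. This is Mochizuki's goodness condition.
\end{secnumber}

\begin{secnumber}\label{n:DM}
Suppose the base is an algebraically closed field of characteristic zero. A connection $M$ on $X^\circ$ has \emph{type} $\Sigma$ if it extends to a vector bundle $L$ on $X$ whose completion at every closed point $P$ has the form
\begin{equation}\label{e:formal}
\widehat L_P=\bigoplus_a L_a\otimes\ee^{Q_a},
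\end{equation}
where $L_a$ is a logarithmic connection with nilpotent residues, possibly zero. Let $\cT(\Sigma)$ be the category of these connections.

We recall the standard properties of this notion; see \cite[\S5.3]{Ked11} and \cite[\S2.7]{Moc11}. The bundle $L$ is the \emph{Deligne--Malgrange lattice}. It exists as soon as the completions of $M$ have lattices of the form \eqref{e:formal}. It is unique, exact in $M$, and compatible with duals and with tensor products whenever the resulting type is again an irregular type. Summands of \eqref{e:formal} with different polar parts have no morphisms or extensions between them. Hence $\cT(\Sigma)$ is stable under subquotients and extensions in the category of all connections on $X^\circ$.

For $P\in D_i^\circ$, let $N_i$ be the residue of $\bigoplus L_a$, acting on the fibre $L_P$. It is horizontal along $D_i^\circ$, so its Jordan type does not depend on $P$.
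\end{secnumber}

\begin{secnumber}
Over a general base $S$, let $\lambda\in\cO(S)^\times$, and let $L$ be a vector bundle on $X$ with a flat relative connection that is meromorphic along $D$. A local basis of $L$ is \emph{normal} if $\theta_i$ acts in it by
\begin{equation}\label{e:normal}
\theta_i+\lambda\,\theta_i(\mathbf Q)+H_i\qquad(1\le i\le d),
\end{equation}
where $\mathbf Q$ is diagonal with entries among the $Q_a$ and the $H_i$ are regular.
\end{secnumber}

\begin{lemma}\label{l:normal}
Let $S$ be an integral noetherian $\mathbb Q$-scheme.

\textup{(i)} If $L$ has a normal basis over the completed local ring at $P$, then it has one in a Zariski neighbourhood of $P$.

\textup{(ii)} If a dense set of geometric fibres have normal bases locally everywhere, then so does $L$.

\textup{(iii)} A normal basis at $P$ gives a decomposition $\widehat L_P=\bigoplus L_a\otimes\ee^{\lambda Q_a}$ with $L_a$ logarithmic. For $P\in D_i^\circ$, the residue $N_i$ is the part of $H_i(P)$ in the positions $(a,b)$ for which $Q_a-Q_b$ is regular at $P$.
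\end{lemma}

\begin{proof}
(i), (ii). Let $\Theta_j$ be the matrix of $\theta_j$ in some basis near a point $P$. The existence of a normal basis depends only on the $\Theta_j$ modulo regular matrices and up to simultaneous conjugation. We prove the assertions for arbitrary tuples of meromorphic matrices near $P$, by induction on the number of the $Q_a$. Shrink the chart so that every non-invertible $x_j$ vanishes at $P$. Subtracting a scalar, assume that one $Q_a$ is zero.

Let $m$ be the largest order of a difference $Q_a-Q_b$. If $m=0$, the condition is that the $\Theta_j$ be regular. Otherwise choose $i$ with $m_i>0$ and put $c_a=\lambda x^m\theta_iQ_a$. Group the indices according to the values $c_a(P)$. There are at least two groups. Wherever a normal basis exists near $P$, we have:
\begin{enumerate}
\item[(a)] the $x^m\Theta_j$ are regular, and $\prod_a(x^m\Theta_i-c_a)\equiv0 \pmod{x^m}$.
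\end{enumerate}
Given (a), the Chinese remainder theorem decomposes $L/x^mL$ according to the groups. Choose any basis of $L$ near $P$ adapted to this decomposition. The transition matrix to a normal basis is the product of a block diagonal matrix and a matrix congruent to $1$ modulo $x^m$. The second factor changes the $\Theta_j$ only by regular matrices. So wherever a normal basis exists, the chosen basis satisfies:
\begin{enumerate}
\item[(b)] the off-diagonal blocks of the $\Theta_j$ are regular;
\item[(c)] each diagonal block has a normal basis with indices in its own group.
\end{enumerate}
Conversely, (b) and (c) give a normal basis.

Regularity of a matrix, and conditions (a) and (b), assert the vanishing of sections of sheaves $\cO/x^{m'}$. This can be tested after completion. It can also be tested on a dense set of fibres, since $\cO/x^{m'}$ is an iterated extension of structure sheaves of smooth $S$-schemes. Condition (c) is covered by the induction hypothesis.

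(iii) This is the classical splitting by successive approximation. The iteration is written out in the proof of Proposition \ref{p:uniform}. Here a pair $(a,b)$ is ``far'' if $Q_a-Q_b$ has a pole at $P$, and $\theta$ is the sum of the $\theta_i$ with $x_i(P)=0$. The factors $\delta_{ab}$ of that proof lie in the maximal ideal. So the iteration converges in the completed local ring, to a gauge transformation equal to $1$ at $P$. The formula for $N_i$ follows from \eqref{e:iteration}.
\end{proof}

\begin{rem}\label{r:algebraic}
The same induction shows that the exponential factors of an unramified good algebraic connection are defined \'etale locally. One works over the henselian local ring, subtracts the scalar part of the $\Theta_j$, and separates the eigenvalues of $x^m\Theta_i$ by Hensel's lemma. This produces the polar parts of all $\theta_jQ_a$, and termwise integration gives those of the $Q_a$.
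\end{rem}

\subsection{Good models}

\begin{secnumber}\label{n:model}
Choose a faithful representation $V$ of $G$. For large $t$, the group $G$ is the stabiliser in $\GL(V)$ of a vector $\tau$ in
\[
T(V)=\bigoplus_{0\le a,b\le t}V^{\otimes a}\otimes (V^\vee)^{\otimes b},
\]
after allowing repetitions of summands \cite[I, Proposition 3.1]{Del82}. We may arrange that $T(V)$ contains any given finite set of representations. A $G$-connection is then a connection $M$ together with a horizontal section $\tau_M$ of $T(M)$ such that one fibre of $(M,\tau_M)$, hence every fibre, is isomorphic to $(V,\tau)$.

Let $E$ have rational exponents. A \emph{good model} of $E$ is a complex pair $(X,D)$ with an action of a finite group $\Gamma$ and a $\Gamma$-invariant map $X\to\overline U$, subject to two conditions. First, $X^\circ$ is a $\Gamma$-torsor over a dense open subset of $U$. Second, the pullback of $E(T(V))$ has some type $\Sigma_T$. We take $\Sigma_T$ minimal, and we let $\Sigma\subset\Sigma_T$ be the minimal type of $E(V)$. Then $T(-)$ maps $\cT(\lambda\Sigma)$ to $\cT(\lambda\Sigma_T)$.

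Good models exist. By \cite[Theorem 8.1.3]{Ked11} and \cite[Theorem 16.2.1]{Moc11}, there is a projective modification of $\overline U$ on which $E(T(V))$ has a good formal decomposition at each point after a Kummer cover. Since the exponents are rational, a further Kummer cover makes the residues of the Deligne--Malgrange lattice nilpotent. By Remark \ref{r:algebraic}, the exponential factors are defined on \'etale neighbourhoods in these covers, and finitely many neighbourhoods suffice. Normalise in a Galois extension of $\C(U)$ containing their function fields, and take an equivariant resolution $X$. Every point of $X$ has a Zariski neighbourhood mapping to one of the chosen neighbourhoods. Goodness and nilpotence of residues are preserved by such pullbacks, because boundary coordinates pull back to units times monomials.
\end{secnumber}

\subsection{Moduli and rigidity}\label{ss:moduli}

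\begin{secnumber}
Fix a good model. Spread out $X$, the $D_i$, $\Gamma$, $\Sigma$, $\Sigma_T$, $G$ and $\tau$ over a finitely generated ring $A\subset\C$ that is smooth over $\mathbb Z$. Put $\Lambda=\Spec A_{\mathbb Q}[\lambda^{\pm1}]$. Over a geometric point of $\Lambda$, consider the $\Gamma$-equivariant $G$-connections $(M,\tau_M)$ on $X^\circ$ such that $M$ has type $\lambda\Sigma$ and each $N_i$ has the same Jordan type as for $E$.

We identify such an object with its lattice. Equivariant vector bundles on $X$ with a flat connection of bounded pole order and a tensor form an algebraic stack, locally of finite type over $\Lambda$. By Lemma \ref{l:normal}, our objects are the geometric points of a reduced locally closed substack $\cM$.

Mochizuki's boundedness theorem \cite[Theorem 1.9]{Moc26} concerns a smooth projective family of complex normal crossings pairs. It says that the Deligne--Malgrange lattices of all good flat bundles on the fibres, of bounded rank and pole order, occur in one family of finite type. Hence $\cM$ is of finite type over $\Lambda$.

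Let $\kappa$ be an algebraically closed field over $\Lambda$. A point of $\cM(\kappa)$ is \emph{rigid} if it is open in $\cM_\kappa$.
\end{secnumber}

\begin{lemma}\label{l:finite}
A point $E'\in\cM(\kappa)$ is rigid if and only if every $\kappa[[\eps]]$-point of $\cM_\kappa$ specialising to $E'$ is constant. The rigid points form a constructible subset of $\cM$, and their number in a geometric fibre is uniformly bounded.
\end{lemma}

\begin{proof}
If $E'$ is open, such an arc factors through the residual gerbe $B\Aut(E')$ and is therefore constant. If $E'$ is not open, it lies in the closure of its constructible complement. Then some arc through $E'$ has its generic point in that complement.

A point is open exactly when $\dim_{E'}\cM_\kappa=-\dim\Aut(E')$, which is a constructible condition. The number of open points is at most the number of irreducible components of $\cM_\kappa$, and this is bounded.
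\end{proof}

\begin{lemma}\label{l:arcs}
The $\kappa[[\eps]]$-points of $\cM_\kappa$ specialising to $E'$ correspond to the equivariant formal deformations $(M_j,\tau_j)_{j\ge1}$ of $E'$ on $X^\circ$ with the following property. For each $i$, the limit of the residues $N_i$ of the $M_j$ is nilpotent over $\kappa(\!(\eps)\!)$ and has the prescribed Jordan type.
\end{lemma}

\begin{proof}
As a connection over $\kappa$, each $M_j$ is an iterated self-extension of $M_1$. So it has type $\lambda\Sigma$, and its residues are defined. By exactness, the lattices $L_j$ of the $M_j$ form a compatible flat system. Their pole orders are bounded in terms of $\Sigma$. Grothendieck's existence theorem algebraises them, together with the connection, the tensor and the action of $\Gamma$.

The decompositions \eqref{e:formal} commute with $\eps$ and give normal bases in the completions at the closed points. By Lemma \ref{l:normal}(i) and properness, normal bases exist everywhere. We thus obtain a point of $\cM$. Conversely, Lemma \ref{l:normal}(iii) shows that the truncations of a $\kappa[[\eps]]$-point of $\cM$ are Deligne--Malgrange lattices.
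\end{proof}

\begin{coro}\label{c:E-rigid}
If $E$ is rigid in the sense of \ref{n:rigid}, then it is a rigid point of $\cM$ over $\lambda=1$.
\end{coro}

\begin{proof}
Take an arc through $E$ and a general point $P\in D_i^\circ$, with stabiliser $\Gamma_P$. On a $\Gamma_P$-stable transverse formal disc, the equivariant $G$-connection is determined by the fibre $(L_P,\tau_P)$ with three further structures: its grading by exponential factors, its $\Gamma_P$-action, and $N_i$.

The first two amount to a homomorphism from a reductive group to $G$, so they are constant along the arc up to conjugation. Let $H\subset G$ be their centraliser, which is reductive. Then $N_i$ lies in $\operatorname{Lie}H$. Every $H$-orbit in $\operatorname{Lie}H$ is open in the intersection of $\operatorname{Lie}H$ with its $\GL(V)$-orbit \cite{Ric67}. So $N_i$ is constant as well.

The arc therefore preserves the formal types along all divisors of $\overline U$ outside $X^\circ/\Gamma$. Along divisors of $U$ these types are trivial, so the formal deformation extends to $U$. It is constant by assumption.
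\end{proof}

\begin{coro}\label{c:transport}
Consider two geometric points of $\Lambda$ with the same field $\kappa$, and for each of them a full subcategory of $\cT(\lambda\Sigma_T)$ that is stable under extensions. Let $\Psi$ be an exact $\kappa$-linear equivalence between these subcategories. Assume that:
\begin{enumerate}
\item[\textup{(a)}] $\Psi$ matches the objects of type $\lambda\Sigma$, commutes with $T(-)$ on them, and commutes with $\Gamma$;
\item[\textup{(b)}] $\Psi$ preserves the fibre functor at suitable points of $X^\circ$;
\item[\textup{(c)}] for each $i$, $\Psi$ preserves the functor $(L_P,N_i)$ at suitable points of $D_i^\circ$, up to a fixed non-zero scaling of $N_i$.
\end{enumerate}
Then $\Psi$ takes points of $\cM$ in its domain to points of $\cM$, and rigid points to rigid points.
\end{coro}

\begin{proof}
The first assertion is clear. Every $M_j$ in Lemma \ref{l:arcs} lies in the subcategory containing $M_1$. Duals over $\kappa[\eps]/\eps^j$ can be identified with duals over $\kappa$. Tensor products over $\kappa[\eps]/\eps^j$ are cokernels of maps between tensor products over $\kappa$. Hence $\Psi$ identifies the formal deformations of Lemma \ref{l:arcs} on the two sides, and it matches the constant ones. Apply Lemma \ref{l:finite}.
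\end{proof}

\section{Frobenius pullback of irregular connections}\label{s:Phi}

In this section $k$ is a finite field of characteristic $p>2$, and $(X,D,\Sigma)$ is defined over $W(k)$. We assume that $|m|=\sum m_i<p$ for the orders $m$ of all $Q_a$ and $Q_a-Q_b$. Connections have coefficients in $\C_p$, with $|p|=p^{-1}$, so $|\pi|=p^{-1/(p-1)}$. A superscript $\sigma$ denotes base change by the Frobenius of $W(k)$. All functors are $\C_p$-linear.

\subsection{Logarithmic modules on boxes}

\begin{secnumber}
For a chart $Y$, let $\cY$ be the affinoid generic fibre of its $p$-adic completion. A \emph{box} is a subdomain
\[
B=\{z\in\cY:\alpha_i\le|x_i(z)|\le\beta_i\},\qquad 0\le\alpha_i\le\beta_i\le1,\quad\beta_i>0.
\]
It is a box \emph{around} $s\in[0,1]^d$ if $\prod[\alpha_i,\beta_i]$ is a neighbourhood of $s$ in $[0,1]^d$. If a box is given around every $s$, finitely many of them cover $\cY$. We ignore those $s$ around which small boxes are empty.

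For $Q$ of order $m$, put $\|Q\|_s=s^{-m}\in[1,\infty]$. This equals $\max(1,|Q(z)|)$ at any Berkovich point $z$ with $|x(z)|=s$. So it satisfies the ultrametric inequality.
\end{secnumber}

\begin{secnumber}\label{n:radius}
If $|u_i-1|<1$ for all $i$, the map $x\mapsto ux$ lifts by \'etaleness to an automorphism of $\cY$ that preserves every box. A \emph{log module} on a box is a vector bundle with a flat logarithmic connection and nilpotent residues. Its Taylor series is
\[
u^\theta=\sum_{\nu\in\mathbb N^d}\binom{\theta}{\nu}(u-1)^\nu.
\]
On functions, the operators $\binom\theta\nu$ have norm at most $1$.

The module has \emph{radius $>\eta_0$} if this series converges in operator norm for $|u_i-1|\le\eta$, for some $\eta\in(\eta_0,1)$. The series then gives parallel transport on the tube $\{|x_i'/x_i-1|\le\eta\}$ of the logarithmic diagonal. This tube does not depend on the coordinates. The condition is stable under duals, tensor products and subquotients. It is stable under extensions by the Poincar\'e lemma on open polydiscs.

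If $Q$ has order $m$, then $|Q(ux)-Q(x)|\le\eta|x^{-m}|$ for $|u_i-1|\le\eta$. So if $\|Q\|_s<R$, then $\ee^{\pi Q}$ is a log module of radius $>1/R$ on a small box around $s$.
\end{secnumber}

\begin{secnumber}
Let $F:\cY\to\cY^\sigma$ be the lift of the relative Frobenius with $F^*x_i=x_i^p$. It maps a box $B$ around $s$ onto a box $B'$ around $s^p$, and $B'=B/\mu_p^d$. The next lemma is the usual Frobenius descent.
\end{secnumber}

\begin{lemma}\label{l:descent}
Let $1<R\le\sqrt p$. Then $F^*$ is an equivalence from log modules of radius $>1/R$ on $B'$ to log modules of radius $>R^{-1/p}$ on $B$. It multiplies residues by $p$.
\end{lemma}

\begin{proof}
We have $R^{-1/p}>|\pi|=|\zeta_p-1|$. For $|\pi|<\eta<1$, the map $u\mapsto u^p$ makes $\{|u-1|\le\eta\}$ a $\mu_p$-torsor over $\{|u-1|\le\eta^p\}$. This gives the assertion about the radius of a pullback.

Let $M$ on $B$ have radius $>R^{-1/p}$. Parallel transport defines a horizontal action of $\mu_p^d$ on $M$, which is the tautological action if $M$ is a pullback. At a point with $x_i=0$, an element $\zeta$ of the $i$-th factor acts on the fibre by $\exp(N\log\zeta)=1$, where $N$ is the nilpotent residue. So all stabilisers act trivially on the fibres, and $M=F^*M'$ for the vector bundle $M'$ of invariants. The connection descends to $M'$. Parallel transport on the tube of radius $\eta$ is equivariant in both variables, so it descends to the tube of radius $\eta^p$. Thus taking invariants is a quasi-inverse to $F^*$.
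\end{proof}

\begin{secnumber}\label{n:Dwork}
Dwork's series $\exp(\pi(Z^p-Z))$ converges for $|Z|<p^{(p-1)/p^2}$, and so does its inverse. Let $Q\in\cO(Y-D)$ have order $m$, and suppose that $\|Q\|_s<p^{1/(2p)}$. Then $F^*Q^\sigma=Q^p+p\,g\,x^{-pm}$ with $|g|\le1$. Hence
\[
\vartheta_Q=\exp\bigl(\pi(Q^p-Q)\bigr)\cdot\exp\bigl(\pi p\,g\,x^{-pm}\bigr)
\]
is a unit on a small box around $s$. It is a horizontal isomorphism
\[
\vartheta_Q:F^*\ee^{\pi Q^\sigma}\xrightarrow{\ \sim\ }\ee^{\pi Q}.
\]
We have $\vartheta_{Q+Q'}=\vartheta_Q\vartheta_{Q'}$, by the corresponding identity of convergent power series.
\end{secnumber}

\subsection{The categories $\cC_R$}

The next lemma separates two exponential factors as soon as their difference $Q$ exceeds the inverse of the Taylor radius. It applies even when $\pi Q$ is very small.

\begin{lemma}\label{l:vanish}
Let $M$ be a log module on a box $B$ whose Taylor series converges for $|u_j-1|\le\eta<1$. Let $Q$ have order $m$ with $|m|<p$. Suppose that $\delta=\sup_B|x^m|<\eta$, and that $\sup_B|x_i|<1$ for some $i$ with $m_i>0$. Then $\theta_i$ is bijective on $\Gamma\bigl(B,(M\otimes\ee^{\pi Q})(*D)\bigr)$. In particular, the de Rham complex of this module is acyclic.
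\end{lemma}

\begin{proof}
Write $\theta=\theta_i$ and $y=x^m$, and let $u$ scale only the $i$-th coordinate. Replace the norm on $M(B)$ by the equivalent norm $\sup_b\eta^b\|\binom\theta bv\|$. The product $\binom\theta a\binom\theta b$ is an integral combination of the $\binom\theta c$ with $c\le a+b$. So in the new norm, $\|\binom\theta b\|\le\eta^{-b}$ for all $b$. The same bound holds on each lattice $x^{-l}M(B)$, since its Taylor series differs by the factor $u^{-l_i}$.

We have $y\,(Q(ux)-Q(x))=\sum_{j\ge1}f_j(u-1)^j$ with $|f_j|\le1$. The function
\[
f_1=-m_i\,yQ+\theta(yQ)
\]
has absolute value $1$ everywhere on $B$. Indeed, $|yQ|=1$ on $B$, the integer $m_i$ is prime to $p$, and $\theta(yQ)$ is $x_i$ times an integral function. Write
\[
\exp\bigl(\pi(Q(ux)-Q(x))\bigr)=\sum_{a\ge0}c_a(u-1)^a.
\]
For $j\ge1$ we have $|\pi^j/j!|\le|\pi|$, with equality when $j$ is a power of $p$. Hence, for $a\ge1$, the function $y^ac_a$ is analytic on $B$ and
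\[
\Bigl|\,y^ac_a-\frac{\pi^a}{a!}f_1^a\Bigr|\le|\pi|\delta.
\]

Let $r$ be a power of $p$. Multiplying the two Taylor series gives
\[
y^r\binom{\theta+\pi\theta(Q)}{r}=\sum_{b=0}^r y^b\,(y^{r-b}c_{r-b})\binom\theta b.
\]
The term $b=0$ is multiplication by a unit of constant absolute value $|\pi|$. The terms with $0<b<r$ have norm at most $|\pi|\delta/\eta$. The last term has norm at most $(\delta/\eta)^r$, which is less than $|\pi|$ for large $r$.

For such $r$ the operator is bijective on each $x^{-l}M(B)$, hence on their union. On the union $y$ is invertible, so the binomial is bijective. Therefore so is its factor $\theta+\pi\theta(Q)$. The de Rham complex is the Koszul complex of the commuting operators $\theta_j$, so it is acyclic.
\end{proof}

\begin{definition}
Let $R>1$. An \emph{$R$-presentation} of a vector bundle $L$ with meromorphic connection on a box is a horizontal decomposition
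\begin{equation}\label{e:pres}
L=\bigoplus_a L_a\otimes\ee^{\pi Q_a},
\end{equation}
where the $Q_a\in\cO(Y-D)$ represent sections of $\Sigma$ and the $L_a$ are log modules of radius $>1/R$. We let $\cC_R(\Sigma)\subset\cT(\pi\Sigma)$ be the full subcategory of connections whose lattice has an $R$-presentation on a box around every $s$, for each chart of some covering of $X_k$.
\end{definition}

Two indices $a,b$ are \emph{near} at $s$ if $\|Q_a-Q_b\|_s<R$, and \emph{far} otherwise. Nearness is an equivalence relation. By \ref{n:radius}, after shrinking the box around $s$ we can merge near summands and use any chosen representative of each class. We call the resulting presentation \emph{separated}. By Lemma \ref{l:vanish}, far summands have no morphisms or extensions between them on a small box around $s$.

\begin{prop}\label{p:ext}
The category $\cC_R(\Sigma)$ is stable under extensions in the category of connections on $X^\circ_{\C_p}$.
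\end{prop}

\begin{proof}
Let $M$ be an extension of two objects of $\cC_R(\Sigma)$. It has type $\pi\Sigma$, and its lattice $L$ is an extension of their lattices. Around $s$, choose separated presentations of the two objects with the same representatives. By Lemma \ref{l:vanish}, on a smaller box we have
\[
L(*D)=\bigoplus_a M_a\otimes\ee^{\pi Q_a},
\]
where $M_a$ is an extension of the two corresponding log modules with poles allowed. Complete at the points of $D$ and use the uniqueness of the Deligne--Malgrange lattice. This shows that $L$ splits accordingly, and that its part in $M_a$ is a log module. That part has radius $>1/R$ by \ref{n:radius}.
\end{proof}

\subsection{The functor $\Phi$}

\begin{theorem}\label{t:Phi}
For $1<R\le\sqrt p$ there is a canonical exact equivalence
\[
\Phi:\cC_R(\Sigma^\sigma)\xrightarrow{\ \sim\ }\cC_{R^{1/p}}(\Sigma)
\]
with the following properties.

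\textup{(i)} It is compatible with decreasing $R$, with inclusions of types, and with automorphisms of $(X,D,\Sigma)$. It commutes with duals and tensor products whenever the resulting types satisfy the assumptions of this section.

\textup{(ii)} On a strict neighbourhood of the tube of $X_k^\circ$, it is the usual Frobenius pullback.

\textup{(iii)} If $P\in D_i(\C_p)$ reduces to a point of $D_i^\circ$, then the fibre of $\Phi(L)$ at $P$ is functorially the fibre of $L$ at $F(P)$, with $N_i$ multiplied by $p$.
\end{theorem}

\begin{proof}
\emph{Step 1: objects.} Given an $R$-presentation $L=\bigoplus L_a\otimes\ee^{\pi Q_a^\sigma}$ on a box $B'$, define on $B=F^{-1}(B')$
\[
\Phi(L)=\bigoplus_aF^*L_a\otimes\ee^{\pi Q_a}.
\]
By Lemma \ref{l:descent}, this is an $R^{1/p}$-presentation.

\emph{Step 2: morphisms.} A horizontal map between two presented bundles has components
\[
h_{ba}:L_a\to L_b'\otimes\ee^{\pi Q^\sigma},\qquad Q=Q_b-Q_a.
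\]
Work around a point $s^p$. If $\|Q^\sigma\|_{s^p}\ge R$, then $h_{ba}=0$ there by Lemma \ref{l:vanish}, and we put $\Phi(h_{ba})=0$. Otherwise $\|Q\|_s<R^{1/p}\le p^{1/(2p)}$, and we use \ref{n:Dwork} to put
\[
\Phi(h_{ba})=\vartheta_Q\cdot F^*h_{ba}.
\]
These definitions agree for different $s$. They respect composition, because nearness is an equivalence relation and $\vartheta$ is multiplicative. Applying them to the identity map shows that $\Phi(L)$ is independent of the presentation, up to a canonical isomorphism.

\emph{Step 3: gluing.} Let $F_1,F_2$ be the lifts attached to two charts. On the intersection we have $F_1^*x_i/F_2^*x_i\equiv1\pmod p$. Since $|p|<1/R$, parallel transport gives isomorphisms $F_1^*L_a\simeq F_2^*L_a$ that satisfy the cocycle condition.

These isomorphisms are compatible with Step 2. Indeed, for a near pair, parallel transport on $\ee^{\pi Q^\sigma}$ is multiplication by $\exp(\pi(F_1^*Q^\sigma-F_2^*Q^\sigma))$. This is the ratio of the functions $\vartheta_Q$ for $F_1$ and $F_2$.

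So the local objects glue, over a finite affinoid covering of $X^{\rm an}_{\C_p}$, to a vector bundle with meromorphic connection. It is algebraic by GAGA. Its presentations give \eqref{e:formal} at every closed point, so it defines an object of $\cC_{R^{1/p}}(\Sigma)$.

\emph{Step 4: equivalence.} The classes for the threshold $R$ at $s^p$ are the classes for the threshold $R^{1/p}$ at $s$. Use separated presentations with fixed representatives on both sides. Morphisms are then diagonal, and $\Phi$ is $F^*$ on each summand. By Lemma \ref{l:descent}, $\Phi$ is exact, locally fully faithful and locally essentially surjective. Local full faithfulness provides gluing data for the local antecedents of an object. GAGA then gives a global antecedent.

Properties (i) and (iii) follow from Step 1 and the independence of choices. Around $s=(1,\dots,1)$ every $\ee^{\pi Q_a^\sigma}$ has radius $>1/R$. There the functions $\vartheta_{Q_a}$ identify $F^*L$ with $\Phi(L)$, compatibly with Steps 2 and 3. This proves (ii).
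\end{proof}

We call $M\in\cC_{\sqrt p}(\Sigma)$ \emph{periodic} if $\Phi^hM\simeq M$ for some $h\ge1$ with $\sigma^h=1$.

\begin{coro}\label{c:periodic}
A periodic connection $M$ lies in $\cC_R(\Sigma)$ for every $R>1$. It defines an overconvergent isocrystal $M^\dagger$ on $X_k^\circ$. An isomorphism $\Phi^hM\simeq M$ induces a Frobenius structure on $M^\dagger$ for the $p^h$-th power Frobenius.
\end{coro}

\begin{proof}
The first assertion follows by iterating $\Phi^h$. Take $s=(1,\dots,1)$. For each $R>1$, the Taylor series of $M$ then has radius $>1/R$ on some strict neighbourhood of the tube of $X_k^\circ$. This is the definition of overconvergence. The last assertion is Theorem \ref{t:Phi}(ii).
\end{proof}

\section{Frobenius structures on rigid connections}\label{s:main}

\subsection{$P$-adic convergence of the formal splitting}

Let $(X,D,\Sigma)$ be defined over $A$, as in \S\ref{ss:moduli}.

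\begin{prop}\label{p:uniform}
Let $A_1\subset A(\!(\lambda^{1/n})\!)$ be a finitely generated $A[\lambda^{\pm1}]$-algebra. Let $L$ be a vector bundle on $X_{A_1}$ with a flat meromorphic connection. Suppose that $L$ has normal bases locally everywhere and that its residues are nilpotent. Then there is an integer $C$ such that, for all large $p$ and all $A\to W(k)$, the specialisation of $L$ at $\lambda^{1/n}=\pi^{1/n}$ lies in $\cC_R(\Sigma)$ with $R=|\pi|^{-C}$.
\end{prop}

\begin{proof}
\emph{Step 1: uniform bounds.} Fix a chart $Y$ from a finite covering over $A$. Choose $f_j,g_j\in\cO(Y_{A_1})$ with $\sum g_jf_j=1$ such that $L$ has a normal basis where $f_j$ is invertible. A fixed element of $\cO(Y_{A_1})$ has a pole of finite order in $\lambda$. So there is $c\ge0$, independent of $p$, such that the specialisations of the $f_j$ and $g_j$ are bounded by $|\pi|^{-c}$ on $\cY$.

The affinoids $\cY_j=\{|f_j|\ge|\pi|^c\}$ cover $\cY$. They are stable under $x\mapsto ux$ for $|u_i-1|<|\pi|^{2c}$. Hence $\theta_i$ has norm at most $|\pi|^{-2c}$ on the functions on $B\cap\cY_j$, for every box $B$. The matrices $H_i$ of \eqref{e:normal} are also bounded on $\cY_j$ by a fixed power of $|\pi|^{-1}$. Choose $C\ge2$, independent of $p$, so that $\beta=|\pi|^{2-C}$ bounds all these norms. Then $R=\beta|\pi|^{-2}$.

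\emph{Step 2: splitting one derivation.} Fix $s$ and put $\theta=\sum_{s_i<1}\theta_i$. In the normal basis on $\cY_j$, it acts by $\theta+\pi\theta(\mathbf Q)+H$ with $\|H\|\le\beta$. For a matrix, the subscripts ``near'' and ``far'' denote its parts in the corresponding positions.

Let $(a,b)$ be far, and let $m$ be the order of $Q_a-Q_b$. Then $0<\sum_{s_i<1}m_i<p$. As in Lemma \ref{l:vanish}, the function $x^m\theta(Q_a-Q_b)$ has absolute value $1$ on a small box $B$ around $s$. Since $s^m\le1/R$, we can shrink $B$ so that
\[
\delta_{ab}=\bigl(\pi\,\theta(Q_a-Q_b)\bigr)^{-1}
\]
is analytic of norm $<1/\beta$. We also arrange that $\sup_B|x^{-m}|<R$ for the orders $m$ of near pairs.

On $B\cap\cY_j$ we seek a gauge transformation $g=1+Z$, with $Z=Z_{\rm far}$, that replaces $H$ by a matrix $H'=H'_{\rm near}$. The equations are
\begin{equation}\label{e:iteration}
H'=(H+HZ)_{\rm near},\qquad Z_{ab}=\delta_{ab}\,\bigl(ZH'-\theta Z-H-HZ\bigr)_{ab}\quad\text{for far }(a,b).
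\end{equation}
Substitute the first equation into the second. The right-hand side is then a contraction of the ball $\|Z\|\le1$. Its fixed point satisfies $\|Z\|<1$, and each $Z_{ab}$ is $\delta_{ab}$ times a function of norm at most $\beta$.

\emph{Step 3: the other derivations.} In the new basis, $\theta_i$ acts by $\theta_i+\pi\theta_i(\mathbf Q)+H_i'$, where
\[
H_i'=g^{-1}\bigl([\pi\theta_i(\mathbf Q),Z]+H_ig+\theta_iZ\bigr).
\]
The functions $\pi\theta_i(Q_a-Q_b)\delta_{ab}$ are analytic and bounded by $1$. So $H_i'$ is analytic and $\|H_i'\|\le\beta$. By flatness, $Z'=(H_i')_{\rm far}$ satisfies
\[
\theta Z'+[\pi\theta(\mathbf Q)+H',Z']=0.
\]
This gives $\|Z'\|\le\beta\max\|\delta_{ab}\|\cdot\|Z'\|$, so $Z'=0$. The decomposition into classes is therefore horizontal. The same estimate applies to the far part of the transition matrix on $B\cap\cY_j\cap\cY_{j'}$. Hence the decompositions glue over $B$.

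\emph{Step 4: the radius.} Choose a representative $b$ of a class, and twist the corresponding summand by $\ee^{-\pi Q_b}$. The result is a log module. On each $B\cap\cY_j$, the operators $\theta_i$ on it have norm at most
\[
\gamma=\max\Bigl(\beta,\ |\pi|\max_{m}\sup_B|x^{-m}|\Bigr)<|\pi|R,
\]
where $m$ runs over the orders of near pairs. Since $|\nu!|\ge|\pi|^{|\nu|}$, we get $\|\binom\theta\nu\|\le(\gamma/|\pi|)^{|\nu|}$. So the radius is $>1/R$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{ss:proof}

\begin{secnumber}\label{n:rescale}\textbf{The rescaled family.}
Choose a good model, replace $U$ by $X^\circ/\Gamma$, and take $A$ and $\cM$ as in \S\ref{ss:moduli}. By Corollary \ref{c:E-rigid}, $E$ is a rigid point of $\cM$.

Let $\lambda>0$ be transcendental over $A$. The irregular Riemann--Hilbert correspondence (\cite[Chapter 4]{Moc11}, \cite[Chapter 12]{Sab13}) identifies $\cT(\Sigma_T)$ with the category of Stokes-filtered local systems indexed by $\Sigma_T$ whose graded pieces have unipotent local monodromy. The ordered index sheaves for $\Sigma_T$ and $\lambda\Sigma_T$ are the same. We obtain an equivalence $\cT(\Sigma_T)\simeq\cT(\lambda\Sigma_T)$. It preserves the underlying local systems and their graded pieces, and it respects tensor constructions and the action of $\Gamma$. This equivalence defines $E_\lambda$. By Corollary \ref{c:transport}, $E_\lambda$ is a rigid point of $\cM$.

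Being an open point, $E_\lambda$ is defined over the algebraic closure of $\Frac(A)(\lambda)$ in $\C$. Spread it out, together with finitely many normal bases, over a finitely generated $A[\lambda^{\pm1}]$-algebra $A_1$ inside that field. By Lemma \ref{l:finite}, after localising $A_1$ every geometric fibre of characteristic zero is rigid.

By the theorems of Puiseux and Eisenstein, $A_1$ embeds in $A(\!(\lambda^{1/n})\!)$ for some $n$, after finitely many elements algebraic over $\Frac A$ are adjoined to $A$. We localise so that $A$ is again smooth over $\mathbb Z$. This proves (i).
\end{secnumber}

\begin{secnumber}\textbf{Periodicity.}
Let $C$ be given by Proposition \ref{p:uniform}. Invert finitely many primes in $A$, so that the remaining primes satisfy that proposition and the assumptions of Section \ref{s:Phi} for $\Sigma_T$. Require also that $p\nmid|\Gamma|$ and $p>2C+1$. Then $R=p^{C/(p-1)}<\sqrt p$.

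Fix $A\to W(k)$ with $q=|k|=p^h$. Consider the fibre of $\cM$ at the $\C_p$-point of $\Lambda$ given by this homomorphism and $\lambda=\pi$. Let $\mathcal R$ be the set of its rigid points $(M,\tau_M)$ with $M\in\cC_R(\Sigma)$. By Lemma \ref{l:finite}, $\mathcal R$ is finite, with at most $b$ elements for some $b$ independent of all choices of $k$ and $A\to W(k)$. By \ref{n:rescale} and Proposition \ref{p:uniform}, it contains $E_\pi$.

By Proposition \ref{p:ext} and Theorem \ref{t:Phi}, each application of $\Phi$ satisfies the hypotheses of Corollary \ref{c:transport}. Since $\cC_{R^{1/q}}(\Sigma)\subset\cC_R(\Sigma)$, the functor $\Phi^h$ maps $\mathcal R$ to itself. It is injective on $\mathcal R$ because $\Phi$ is fully faithful. So it is a permutation, and for $f=b!$ there is an isomorphism of equivariant $G$-connections
\[
\Phi^{hf}E_\pi\simeq E_\pi.
\]

By Corollary \ref{c:periodic}, $E_\pi(V)$ is overconvergent on $X_k^\circ$ and has a Frobenius structure that respects $\tau$ and $\Gamma$. These data descend along the finite \'etale cover $X_k^\circ\to U_k$.

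Finally, $E_\pi^\dagger$ and its Frobenius pullback are defined over a finite extension of $W(k)[1/p]$. Horizontal maps between them form a finite-dimensional space that commutes with extension of the coefficient field. The isomorphisms respecting $\tau$ form an algebraic variety in this space. It has a $\C_p$-point, so it has a point over a finite extension. This proves (ii). \qed
\end{secnumber}

\section{Application to monodromy representations}\label{s:mono}

We choose $T(V)$ to contain the representations $V'$ of Theorem \ref{t:mono}. The connections $E_\pi(V')$ are then periodic objects of $\cC_{\sqrt p}(\Sigma_T)$. The two propositions below hold for every periodic connection.

\subsection{Local monodromy}

Let $P$ be a point of $D_1^\circ$ over an unramified extension of $W(k)$. Choose a chart in which $x_1$ defines $D_1$. The \emph{transverse disc} at $P$ is the subset $\Delta$ of the residue polydisc of $P$ on which $x_j=x_j(P)$ for all $j>1$. It is an open unit disc with coordinate $t=x_1$.

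\begin{prop}\label{p:local}
Let $M$ be periodic, with lattice $L$. Then
\[
L|_\Delta\simeq\bigoplus_a\Bigl(\cO_\Delta^{r_a},\ d+\pi\,dQ_a+N_{1,a}\frac{dt}{t}\Bigr),
\]
where $a$ runs over the distinct polar parts at $P$ and $\bigoplus N_{1,a}=N_1$. The formal Levelt--Turrittin decomposition converges on $\Delta$.
\end{prop}

\begin{proof}
Fix $\rho<1$ and $1<R\le1/\rho$. At $s=(s_1,1,\dots,1)$ with $s_1\le\rho$, two indices are far exactly when their polar parts along $D_1$ differ. By Lemma \ref{l:vanish}, separated $R$-presentations with fixed representatives are unique. So they glue over $\{|t|\le\rho\}$, compatibly as $\rho$ and $R$ vary. This gives $L|_\Delta=\bigoplus L_a\otimes\ee^{\pi Q_a}$.

By Corollary \ref{c:periodic}, each $L_a$ has radius $>1/R$ for every $R>1$. Its generic radius of convergence on $|t|=\rho$ is therefore $\rho$. We apply the transfer theorem for a regular singularity with nilpotent residue \cite[Theorem 13.7.1]{Ked10}. It says that the formal gauge transformation from $L_a$ to $d+N_{1,a}\,dt/t$ then converges on $|t|<\rho$. Let $\rho$ tend to $1$.
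\end{proof}

\begin{secnumber}\emph{Proof of Theorem \ref{t:mono}\textup{(i)}.}
Over the Robba ring, the $a$-th summand in Proposition \ref{p:local} is a unipotent module tensored with Dwork's isocrystal of $Q_a$. So wild inertia acts on it through the Artin--Schreier character of the reduction of $Q_a|_\Delta$. If $Q_a$ has a pole, its order is prime to $p$ and its leading coefficient is a unit. Hence the slope of this character is the pole order. The multiplicities $r_a$ are unchanged by rescaling and are constant over $\Spec A_1$. So they are those of $E(V')$. \qed
\end{secnumber}

\begin{rem}\label{r:extend}
Along a divisor of the original variety $U$ that was removed, the exponential factors, the residue and the action of the stabiliser in $\Gamma$ are all trivial. So $E_\pi$ has no singularity there, and $E_\pi^\dagger$ has constant monodromy. By \cite[Theorem 5.2.1]{Ked07}, an overconvergent isocrystal with constant monodromy along the complement of a dense open subset of a smooth variety extends uniquely. Morphisms extend as well, so the tensor $\tau$ and the Frobenius structure do too.
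\end{rem}

\subsection{Global monodromy and companions}

\begin{prop}\label{p:sub}
Let $M$ be periodic. Every sub-isocrystal of $M^\dagger$ over $\C_p$ comes from an algebraic subconnection of $M$.
\end{prop}

\begin{proof}
For $0<\rho<1$, let $X_\rho\subset X^{\rm an}_{\C_p}$ be the connected domain defined in every chart by $|x_i|\ge\rho$ for all $i$. A sub-isocrystal is given by a subconnection $M'$ on some $X_\rho$. We first extend it to $(X^\circ)^{\rm an}$.

On a small box disjoint from $D$, Lemma \ref{l:vanish} shows that the summands of a separated presentation have no non-zero subquotient in common. So every subconnection is the sum of its intersections with these summands, and it inherits a presentation. The proof of Theorem \ref{t:Phi} is local. It therefore shows that $\Phi^h$ gives a bijection from the subconnections of $M$ on $X_{\rho^{p^h}}$ to those of $\Phi^hM\simeq M$ on $X_\rho$.

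Replace $h$ by a multiple, and choose a Teichm\"uller point $z$ of the tube of $X_k^\circ$ fixed by $F^h$. The Frobenius structure induces a linear automorphism $\varphi$ of $M_z$. Let $\mathcal S_\rho$ be the set of fibres at $z$ of subconnections on $X_\rho$. It is Zariski closed in the union of the Grassmannians of $M_z$, because it is the fixed locus of the Tannakian group of $M|_{X_\rho}$. We have
\[
\varphi^{-1}(\mathcal S_\rho)=\mathcal S_{\rho^{p^h}}\subset\mathcal S_\rho.
\]
The descending chain of closed sets $\varphi^{-j}(\mathcal S_\rho)$ stabilises, so this inclusion is an equality. Hence $M'$ extends to every $X_\rho$, and so to $(X^\circ)^{\rm an}$.

Now take $s$ for which $I=\{i:s_i=0\}$ is non-empty. Choose a small box $B$ around $s$ with a separated presentation. As above, on $B-D$ we have $M'=\bigoplus M_a'\otimes\ee^{\pi Q_a}$ with $M_a'\subset L_a$. Shrink the radii in the directions $I$. Then $B$ is the product of $B\cap\{x_I=0\}$ with a polydisc. Since the residues are nilpotent, we may also assume that $L_a$ has a presentation $\theta_i+N_{i,a}$ for $i\in I$, with coefficients independent of $x_I$. A subconnection of such a unipotent connection on the punctured polydisc is again independent of $x_I$, and so it extends across $D$ \cite[\S\S3.2--3.3]{Ked07}.

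Thus $M'$ extends to an analytic subbundle of $L$. It is algebraic by GAGA.
\end{proof}

\begin{secnumber}\emph{Proof of Theorem \ref{t:mono}\textup{(ii)}.}
Suppose $E(V')$ is irreducible. Then so is $E_\lambda(V')$, by the equivalence of \ref{n:rescale}. Subconnections of the fibres over $\Spec A_{1,\mathbb Q}$ have type $\lambda\Sigma_T$, so their lattices lie in a bounded family. Reducibility is therefore a constructible condition. After localising $A_1$ in \ref{n:rescale}, every $E_\pi(V')$ is irreducible. Proposition \ref{p:sub}, applied to $\Gamma$-stable subobjects, gives the first assertion.

Now let $G$ be connected semisimple and equal to the differential Galois group of $E$. Write $\mathfrak g=\bigoplus\mathfrak g_i$ as a sum of simple ideals, with adjoint groups $G_i$. By Jordan's theorem, the irreducible representations of the finite subgroups of $G_i$ have bounded dimension. Choose an irreducible representation $V_i$ of $G_i$ of larger dimension. Include the $V_i$ and $\bigotimes\mathfrak g_i$ among the representations $V'$.

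The geometric monodromy group $H\subset G$ acts irreducibly on all of these. Irreducibility on $\bigotimes\mathfrak g_i$ implies that the self-dual $H$-modules $\mathfrak g_i$ are irreducible and pairwise non-isomorphic. So $\operatorname{Lie}H$ is a sum of some of the $\mathfrak g_i$. If it omitted $\mathfrak g_i$, the image of $H$ in $G_i$ would be finite and could not act irreducibly on $V_i$. Hence $H=G$. \qed
\end{secnumber}

\begin{secnumber}\emph{Proof of Theorem \ref{t:mono}\textup{(iii)}.}
The $F$-isocrystal $E_\pi^\dagger(V')$ is irreducible by (ii). Its determinant is trivial, since its Frobenius structure is $G$-valued. An irreducible overconvergent $F$-isocrystal with finite determinant on a smooth variety over a finite field is pure of weight zero and has $\ell$-adic companions \cite{Abe18,AE19}.

On a curve, companions have the same Frobenius-semisimplified Weil--Deligne representations at the boundary; see \cite[Proposition 5.1.3]{XY26} and the references there. So their Swan conductors are the $p$-adic irregularities. On $X$ these are computed by (i). Passing to $X/\Gamma$ divides both the formal and the $p$-adic slopes by the same tame ramification indices. \qed
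\end{secnumber}

\end{document}
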